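\documentclass[a4paper,11pt,fleqn]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,enumitem,mathtools,amsthm,amssymb,mathrsfs}
\usepackage[left=2.2cm,right=2.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\dW}{\delta\mathcal{W}}
\newcommand{\E}{\mathscr{E}}
\DeclareMathOperator{\divop}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator*{\esslimsup}{ess\,lim\,sup}
\DeclareMathOperator*{\esssup}{ess\,sup}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
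\newtheorem{proposition}[definition]{Proposition}
\newenvironment{bfproof}[1][\proofname]{\begin{proof}[\normalfont\bfseries #1]}{\end{proof}}
\setlist[enumerate]{label=(\roman*)}

\title{Existence and Uniqueness\\ for the Willmore Flow of Weak Immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the Cauchy problem for the Willmore flow of a closed surface in $\R^n$ for every weak Lipschitz $W^{2,2}$ immersion, with no restriction on energy, genus or codimension. Up to reparametrization, the solution is unique among weak solutions whose energy has no upward jump of size $\gamma_n$ or more, where $\gamma_n>0$ and $\gamma_3=4\pi$. For spheres in $\R^3$ of energy at most $8\pi$ it is global and converges to a round sphere. This extends a small-energy theorem of Palmurella and Rivi\`ere and answers their question on uniqueness for nonsmooth initial data.
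\end{abstract}

{\small
\setcounter{tocdepth}{1}
\tableofcontents
}

\section{Introduction}

This paper shows that a surface which is merely a weak immersion of finite Willmore energy has one, and only one, evolution by the Willmore flow. We first fix the terminology.

\paragraph{Weak Immersions}
Let $\Sigma$ be a closed, connected, orientable surface with a smooth reference metric $g_\Sigma$, and let $n\ge3$. For an immersion $\Phi:\Sigma\to\R^n$ we write $g$ for the induced metric, $\sigma_g$ for its area measure, $\mathcal A(\Phi)$ for the total area, $A$ for the second fundamental form and $H=\frac12\tr_gA$. The Willmore energy and its $L^2$--gradient are
\begin{equation}\label{eq:operator}
\W(\Phi)=\int_\Sigma|H|^2\,d\sigma_g,\qquad
\dW=\Delta^\perp H+\big\langle A^\circ,\langle H,A^\circ\rangle\big\rangle
=\Delta_gH+\divop_g(S\,d\Phi).
\end{equation}
Here $A^\circ=A-Hg$, and $S=2\langle A,H\rangle-|H|^2g$ is regarded as an endomorphism of the tangent plane. The divergence form is due to \textsc{Rivi\`ere} \cite{Riv08}.

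Following \cite{Riv16}, a \emph{weak immersion} is a Lipschitz map $\Phi\in W^{2,2}(\Sigma,\R^n)$ such that
\begin{equation}\label{eq:Lambda}
\Lambda^{-1}g_\Sigma\le g\le\Lambda g_\Sigma\quad\text{a.e., for some }\Lambda\ge1 .
\end{equation}
The set of these maps is denoted by $\E(\Sigma,\R^n)$. On it $\W$ is finite, and the last expression in \eqref{eq:operator} defines $\dW$ as a distribution.

\paragraph{Willmore Flows}
We study the Cauchy problem
\begin{equation}\label{eq:flow}
\partial_t\Phi=-\dW+d\Phi(U)\quad\text{in }(0,T)\times\Sigma,\qquad\Phi(0)=\Phi_0,
\end{equation}
where the vector field $U$ expresses a choice of gauge. The flow is \emph{normal} if $U=0$. For smooth data the theory goes back to \textsc{Simonett} \cite{Sit} and to \textsc{Kuwert} and \textsc{Sch\"atzle} \cite{KS01,KS02,KS04}.

Rougher data were treated by \textsc{Koch} and \textsc{Lamm} \cite{KoL} and by \textsc{Chen}, \textsc{Hu} and \textsc{Nguyen} \cite{CHN} for Lipschitz graphs, and by \textsc{LeCrone}, \textsc{Shao} and \textsc{Simonett} \cite{LSS} and \textsc{Blatt} and \textsc{Schlierf} \cite{BS} for $C^{1,\alpha}$ surfaces. Such data may have infinite energy, but they are locally Lipschitz graphs, and weak immersions need not be. An example near $0\in\R^2$ is $x\mapsto R(\log\log|x|^{-1})(x,0)$, where $R(s)$ is the rotation of $\R^3$ by the angle $s$ about the first axis.
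\medskip

The study of \eqref{eq:flow} at the level of the energy was begun by \textsc{Palmurella} and \textsc{Rivi\`ere} \cite{PR22}. They work in a class $\mathscr W^{\varepsilon,\delta}_{[0,T)}(S^2,\R^3)$ of maps with $\dW\in L^2((0,T')\times S^2)$ for all $T'<T$. Almost every time slice is required to be a conformal weak immersion, $g=e^{2\lambda}g_{S^2}$, with
\begin{gather}
\W(\Phi)\le4\pi+\varepsilon,\qquad
\|\Phi-I-c\|_{W^{2,2}}+\|e^\lambda-1\|_{L^\infty}\le\delta,\label{eq:PR-small}\\
\int_{S^2}I\,d\sigma_g=0,\qquad\int_{S^2}\Phi\times I\,d\sigma=0.\label{eq:PR-balance}
\end{gather}
Here $I$ is the standard embedding, $\sigma$ its area measure and $c$ the mean value of $\Phi$. Their initial data form a set $\mathscr W^\varepsilon(S^2,\R^3)\subset\E(S^2,\R^3)$ of weak limits of suitably normalized smooth conformal immersions of energy at most $4\pi+\varepsilon$.

\begin{theorem*}[{\cite[Theorem 1.9]{PR22}}]
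For suitable small $\varepsilon,\delta>0$, each $\Phi_0\in\mathscr W^\varepsilon(S^2,\R^3)$ is the initial trace of a solution of \eqref{eq:flow} in $\mathscr W^{\varepsilon,\delta}_{[0,\infty)}(S^2,\R^3)$ which is smooth for $t>0$ and converges to a round sphere.\footnote{It is also asserted in \cite{PR22} that the limit is $I$ itself. We do not use this, and we make no claim about the centre or the radius of the limit.} If $\Phi_0$ is smooth, this class contains no other solution.
\end{theorem*}

Uniqueness for nonsmooth $\Phi_0$ was left open there, as were large energy and higher genus. In \cite{PR24} the same authors bound the existence time of a smooth datum from below, in any genus and codimension, by quantities which are finite for weak immersions. They leave existence for weak data to future work. We know of no earlier uniqueness theorem for general weak immersions as initial data, even of small energy.

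\paragraph{Weak Flows in an Arbitrary Gauge}
We call $\Psi\in\E(\Sigma,\R^n)$ \emph{regular} if $\Psi\circ\chi\in W^{4,2}$ for some bi-Lipschitz homeomorphism $\chi$ of $\Sigma$. Then $\Psi\circ\chi$ is a $C^2$ immersion, and we compute geometric quantities in that parametrization. For $n=3$, being regular just means that the distribution $\dW$ lies in $L^2$, see Theorem \ref{thm:PR}(i).

\begin{definition}[Weak Willmore Flow]\label{def:weak}
A continuous map $\Psi:[0,T)\times\Sigma\to\R^n$ is a \emph{weak Willmore flow} if:
\begin{enumerate}
\item $\Psi(t)\in\E(\Sigma,\R^n)$ for every $t$, and the constant in \eqref{eq:Lambda} is locally bounded on $(0,T)$;
\item $\partial_t\Psi\in L^2_{\rm loc}((0,T),L^q)$ and $\Psi\in L^2_{\rm loc}((0,T),W^{2,q'})$ for some $q\in(1,2]$, where $q'=\frac q{q-1}$;
\item $\Psi(t)$ is regular for a.e.\ $t$, and $\int_0^{T'}\!\int_\Sigma|\dW|^2\,d\sigma_g\,dt<\infty$ for every $T'<T$;
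\item $(\partial_t\Psi)^\perp=-\dW$ almost everywhere.
\end{enumerate}
It is \emph{normal} if $\partial_t\Psi=-\dW$. It is \emph{admissible} if
\begin{equation}\label{eq:jump}
\esslimsup_{t\downarrow t_0}\W(\Psi(t))<\W(\Psi(t_0))+\gamma_n\qquad\text{for every }t_0\in[0,T).
\end{equation}
Here $\gamma_3=4\pi$, and for $n\ge4$ the constant $\gamma_n>0$ is fixed after Theorem \ref{thm:rigidity}.
\end{definition}

The definition asks for no gauge condition, no smallness and no energy identity. The initial datum is only attained uniformly, and the parametrization may degenerate as $t\to0$. Flows with nonincreasing energy are admissible. Since $\W\ge4\pi$, \emph{every} weak Willmore flow in $\R^3$ with $\esssup_t\W<8\pi$ is admissible as well.

\begin{theorem}\label{thm:main}
Let $\Phi_0\in\E(\Sigma,\R^n)$.
\begin{enumerate}
\item \emph{(Existence)} There are a smooth normal Willmore flow $f$ on a maximal time interval $(0,T_{\max})$ and a bi-Lipschitz $W^{2,2}$ homeomorphism $\psi$ of $\Sigma$ such that
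\[
\Phi(0)=\Phi_0,\qquad\Phi(t)=f(t)\circ\psi\quad(t>0)
\]
is an admissible normal weak Willmore flow. On $[0,T_{\max})$ it is continuous in $W^{2,2}$, its metric is continuous in $L^\infty$, and
\begin{equation}\label{eq:energy}
\W(\Phi(t))+\int_0^t\!\int_\Sigma|\dW|^2\,d\sigma_g\,ds=\W(\Phi_0).
\end{equation}
\item \emph{(Uniqueness)} If $\Psi^1,\Psi^2$ are admissible weak Willmore flows on $[0,T)$ with initial datum $\Phi_0$, then $\Psi^2(t)=\Psi^1(t)\circ\varphi_t$ for a continuous family of bi-Lipschitz homeomorphisms $\varphi_t$ with $\varphi_0=\id$. If both flows are normal, then $\Psi^1=\Psi^2$.
\end{enumerate}
\end{theorem}

The map $\psi$ cannot be avoided. The normal flow commutes with reparametrizations, so it smooths the surface but not its parametrization. For spheres in $\R^3$ we obtain two consequences.

\begin{corollary}\label{cor:8pi}
Let $\Phi_0\in\E(S^2,\R^3)$ and $\W(\Phi_0)\le8\pi$. Then $T_{\max}=\infty$ and the flow converges smoothly, up to reparametrization, to a round sphere. If $\Phi_0$ is conformal, it is also the initial datum of a global admissible weak Willmore flow by conformal immersions which is smooth for $t>0$. Any two admissible conformal flows starting at $\Phi_0$ differ by a continuous path in the M\"obius group $\Aut(S^2)$.
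\end{corollary}

By the examples of \textsc{Blatt} \cite{Bla}, the constant $8\pi$ cannot be increased.

\begin{corollary}\label{cor:PR}
If $\varepsilon,\delta>0$ are small enough, two solutions of \eqref{eq:flow} in $\mathscr W^{\varepsilon,\delta}_{[0,T)}(S^2,\R^3)$ with the same initial trace coincide. Thus the solution of \cite[Theorem 1.9]{PR22} is unique for every initial datum in $\mathscr W^\varepsilon(S^2,\R^3)$.
\end{corollary}

Theorem \ref{thm:main}(ii) is a counterpart of the uniqueness theorems of \textsc{Freire} \cite{Fre} and \textsc{Rupflin} \cite{Rup} for the harmonic map flow. A bound on upward jumps of the energy, as in \eqref{eq:jump}, appears in \cite{Rup}.

\paragraph{Outline of the Proof}
The estimates of \cite{KS01,KS02} readily give a limit of flows starting from smooth approximations of $\Phi_0$. For the metric they only give $|\partial_tg|\le o(1)/t$. In Section \ref{sec:existence} we show that the time derivatives of the metric and of the connection are in fact integrable. This is why $\Phi_0$ is attained strongly.

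In Section \ref{sec:elliptic} we show that \eqref{eq:jump} forces $\int\|A\|_{L^\infty}^4\,dt<\infty$ for a short time. Blow-ups are excluded as in \cite{KS04}.

The main step, in Section \ref{sec:distance}, is a differential inequality for the integral over a weak flow of the squared distance to a smooth flow. Its constant depends only on $n$, and it does not require one surface to be a graph over the other. The squared distance is a familiar tool in higher codimension, see \textsc{Ambrosio} and \textsc{Soner} \cite{AS}. Comparing a weak solution with a strong one through an integral functional is the principle of relative entropy methods, used for mean curvature flow by \textsc{Fischer}, \textsc{Hensel}, \textsc{Laux} and \textsc{Simon} \cite{FHLS}.

In Section \ref{sec:uniqueness} we compare $\Psi(t)$ with $f(t+\tau)$. The functional starts at size $O(\tau)$ and grows at most by a factor $C(1+t/\tau)^{1/2}$, so it vanishes as $\tau\to0$. The idea that a small scale-invariant curvature bound makes solutions separate too slowly for nonuniqueness was used by \textsc{Hershkovits} \cite{Her} for the mean curvature flow of Reifenberg sets.

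\paragraph{Final Comments}
We do not know whether \eqref{eq:jump} can be dropped, or whether $4\pi$ is the best constant in it. For the harmonic map flow some such condition is needed \cite{BDH,Top02}. For $n\ge4$ our constant $\gamma_n$ is not explicit, and the regularity of almost every slice is part of Definition \ref{def:weak}. Branched initial data are not treated.

\section{Preliminaries}

We collect the results from the literature on which the proofs rely. The norms $\|\cdot\|_r$ are those of $L^r$ for the induced metric, and $B_\rho(y)$ is a ball in $\R^n$. Two elementary lemmas on weak immersions and weak flows are proved in the appendices.

\begin{theorem}[\cite{MS,Sim}, {\cite[Appendix]{KS04}}]\label{thm:Simon}
Let $F:M\to\R^n$ be a $C^2$ immersion of a surface without boundary.
\begin{enumerate}
\item As long as $F^{-1}(\overline{B_\rho(y)})$ is compact, the quantity
\[
\Theta_F(y,\rho)=\int_{F^{-1}(B_\rho(y))}\Big(\frac{1+\langle F-y,H\rangle}{\rho^2}+\frac{|H|^2}4\Big)d\sigma_g
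\]
is nondecreasing in $\rho$. It tends to $\pi\,\#F^{-1}(y)$ as $\rho\to0$.
\item If $M$ is closed and connected, then $\W(F)\ge4\pi$ and, with $C=C(n)$,
\begin{gather}
\sigma_g(F^{-1}(B_\rho(y)))\le C\W(F)\rho^2,\qquad(\diam F(M))^2\le C\mathcal A(F)\W(F),\label{eq:area}\\
\|\zeta\|_2\le C\int_M\big(|d\zeta|+|H||\zeta|\big)\,d\sigma_g\quad\text{for every Lipschitz function }\zeta.\label{eq:MS}
\end{gather}
\end{enumerate}
\end{theorem}

Note that the integrand of $\Theta_F$ is at least $(\rho^{-1}-|H|/2)^2\ge0$.

\begin{theorem}[{\cite[Theorem 1.2]{KS02}, \cite[Theorem 3.5]{KS01}, \cite[Theorem 5.2]{KS04}}]\label{thm:KS}
There are positive constants $\varepsilon_1(n)$, $c_1(n)$, $C_k(n)$ such that the smooth normal Willmore flow starting at a smooth immersion $f_0:\Sigma\to\R^n$ has the following properties.
\begin{enumerate}
\item If $\int_{f_0^{-1}(B_\rho(y))}|A|^2d\sigma_g\le\varepsilon^2\le\varepsilon_1^2$ for all $y\in\R^n$, the flow exists on $[0,c_1\rho^4]$. On that interval $\|\nabla^kA(t)\|_\infty\le C_k\,\varepsilon\,t^{-(k+1)/4}$ for all $k\ge0$.
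\item If $\Sigma=S^2$, $n=3$ and $\W(f_0)\le8\pi$, the flow is global and converges smoothly, up to reparametrization, to a round sphere.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.7]{KS01}, \cite[Lemma 4.1]{KS04}, \cite{Bry}}]\label{thm:rigidity}
There is $\varepsilon_2(n)>0$ with the following property. Let $F:M\to\R^n$ be a smooth proper immersion of a connected noncompact surface with $\dW=0$ and $\int_M|A|^2d\sigma_g<\infty$. Then $F(M)$ is a plane in each of these cases:
\begin{enumerate}
\item $\int_M|A|^2d\sigma_g<\varepsilon_2$;
\item $n=3$, $F$ is an embedding, $M$ has genus zero, $\W(F)<4\pi$, and the density at infinity $\theta_\infty=\lim_{R\to\infty}\sigma_g(F^{-1}(B_R(0)))/(\pi R^2)$ is less than $2$.
\end{enumerate}
\end{theorem}

In case (ii), the lemma quoted from \cite{KS04} says that an inversion of $F(M)$ closes up to a smooth Willmore surface of energy $\W(F)+4\pi<8\pi$. This surface is a sphere, so it is round by \cite{Bry}. For $n\ge4$ we set $\gamma_n=\min\{\varepsilon_2/4,4\pi\}$.

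\begin{theorem}[\cite{Lan,Bre}, {\cite[Theorem 4.2]{KS01}}]\label{thm:compact}
Let $F_j:\Sigma\to\R^n$ be $C^2$ immersions with $|A_j|\le C$ and with uniformly bounded area in each ball $B_R(0)$. Let $x_j\in\Sigma$ be such that $F_j(x_j)$ is bounded. Along a subsequence there is a proper immersion $F:M\to\R^n$ of a connected surface, with a point $o\in M$, such that:
\begin{enumerate}
\item for each compact connected subsurface $K\ni o$ and large $j$ there are embeddings $\iota_j:K\to\Sigma$ with $\iota_j(o)=x_j$ and $F_j\circ\iota_j\to F$ in $C^1$, and the corresponding local graph representations converge in $C^1$;
\item if $\mathcal A(F_j)$ and all $\|\nabla^kA_j\|_\infty$ are bounded, then $M=\Sigma$, the $\iota_j$ are diffeomorphisms, and the convergence is smooth.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{All,Hut}]\label{thm:varifold}
Consider a sequence of integral $2$-varifolds in an open subset of $\R^n$, with bounded mass and with generalized second fundamental forms bounded in $L^2$. A subsequence converges to an integral varifold with generalized second fundamental form in $L^2$. This form is determined by the varifold, and its $L^2$ norm on any open set is lower semicontinuous along the subsequence.
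\end{theorem}

\begin{theorem}[{\cite[Theorem 4.1, Propositions 5.2 and 5.3, Lemma 3.1]{PR22}}]\label{thm:PR}\leavevmode
\begin{enumerate}
\item A conformal weak immersion of a disc into $\R^3$ with $\dW\in L^2$ belongs to $W^{4,2}_{\rm loc}$.
\item For small $\varepsilon,\delta$, a solution of \eqref{eq:flow} in $\mathscr W^{\varepsilon,\delta}_{[0,T)}(S^2,\R^3)$ satisfies $\Phi\in L^2((0,T'),W^{4,2})$ and $U\in L^2((0,T'),L^{3/2})$ for every $T'<T$.
\item The map $\alpha\mapsto\big(\int I\,\alpha^\star d\sigma,\int(I\circ\alpha)\times I\,d\sigma\big)$ from $\Aut(S^2)$ to $\R^6$ has invertible differential at the identity.
\end{enumerate}
\end{theorem}

Weak immersions have bi-Lipschitz isothermal coordinates \cite{Riv16}, so (i) gives the description of regular immersions in $\R^3$ stated in the introduction. In (ii) and in Corollary \ref{cor:PR}, the term $\partial_t\Phi$ in \eqref{eq:flow} is the distributional derivative. Theorem \ref{thm:PR} is not used in the proof of Theorem \ref{thm:main}.

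\section{Consequences of the Kuwert--Sch\"atzle Estimates}\label{sec:existence}

Existence will follow from an a priori estimate for the metric $g$ and its Christoffel symbols $\Gamma$. Recall that $\partial_t\Gamma$ is a tensor.

\begin{proposition}\label{prop:integrable}
Let $f$ be a normal Willmore flow, smooth on $[0,T_0]\times\Sigma$, such that $\|\nabla^kA(t)\|_\infty\le M_kt^{-(k+1)/4}$ for all $k$. Then
\begin{equation}\label{eq:integrable}
\int_0^{T_0}\big(\|\partial_tg\|_\infty+\|\partial_t\Gamma\|_2\big)\,dt\le C,
\end{equation}
where $C$ depends only on $n$, on the $M_k$ and on an upper bound for $\W(f(0))$.
\end{proposition}

\begin{bfproof}
Write $V=\dW$. In this proof $\nabla$ and $\Delta$ refer to the normal connection, and $*$ denotes contractions with universal coefficients. For normal-valued tensors $\phi$ we have the standard formulas \cite[Section 2]{KS02}
\begin{equation}\label{eq:evolution}
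\begin{gathered}
\partial_tg=2\langle A,V\rangle,\qquad
\partial_t\Gamma=\nabla A*V+A*\nabla V,\qquad
\partial_t^\perp A=-\nabla^2V+A*A*V,\\
[\partial_t^\perp,\nabla]\phi=(\nabla A*V+A*\nabla V)*\phi,\qquad
[\nabla,\nabla]\phi=A*A*\phi .
\end{gathered}
\end{equation}

\textit{Step 1: the velocity.}
Differentiating the first expression for $V$ in \eqref{eq:operator} and commuting derivatives, we get
\[
\partial_t^\perp\nabla^kV+\tfrac12\Delta^2\nabla^kV=\sum_{i=0}^{k+2}P_{k+4-i}*\nabla^iV .
\]
Here $P_l$ is a sum of products of factors $\nabla^jA$ of total weight $l$, where $\nabla^jA$ has weight $j+1$. Thus $|P_l|\le Ct^{-l/4}$. Also $|\partial_tg|\le C/t$, and integration by parts gives
\[
\|\Delta\phi\|_2^2\ge\|\nabla^2\phi\|_2^2-Ct^{-1/2}\|\nabla\phi\|_2^2-Ct^{-1}\|\phi\|_2^2 .
\]
Set $b_k(t)=t^{(k+2)/4}\|\nabla^kV\|_2$. Testing the equation with $\nabla^kV$ yields
\[
t\frac{d}{dt}b_k^2+b_{k+2}^2\le Cb_{k+1}^2+Cb_k\sum_{i=0}^{k+2}b_i .
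\]
Integration by parts also gives $b_i^2\le Cb_{i-1}b_{i+1}$. Hence $b_i\le s\,b_{k+2}+C_sb_0$ for $i\le k+1$ and every $s>0$, and therefore
\[
t\frac d{dt}b_k^2+\frac12b_{k+2}^2\le Cb_0^2 .
\]
We have $b_k(0)=0$ and $\int_0^{T_0}b_0^2\,\frac{dt}t=\int_0^{T_0}\|V\|_2^2\,dt\le\W(f(0))$. It follows that $b=b_0+\dots+b_5$ satisfies
\begin{equation}\label{eq:b}
\int_0^{T_0}b^2\,\frac{dt}t\le C .
\end{equation}

\textit{Step 2: the curvature.}
Near each point, $f(t)$ is a graph of bounded slope over a disc of radius comparable to $t^{1/4}$. On these discs we apply the embeddings $W^{1,2}\subset L^4$ and $W^{1,4}\subset L^\infty$ to $|\nabla^{k+1}V|$ and $|\nabla^kV|$ respectively. This gives
\[
t^{(k+3)/4}\|\nabla^kV\|_\infty\le C(b_k+b_{k+1}+b_{k+2})\le Cb\qquad(k\le3).
\]
By \eqref{eq:evolution} we then have $\big|\partial_t|\nabla^lA|\big|\le Ct^{-(l+5)/4}b$ for $l=0,1$. Integrating from $t$ to $T_0$, we see that $a(t)=t^{1/4}\|A\|_\infty+t^{1/2}\|\nabla A\|_\infty$ satisfies
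\[
a(t)\le C\Big(\frac t{T_0}\Big)^{1/4}+C\int_t^{T_0}\Big(\frac ts\Big)^{1/4}b(s)\,\frac{ds}s .
\]
Young's convolution inequality on the multiplicative group $(0,\infty)$ and \eqref{eq:b} give $\int_0^{T_0}a^2\,\frac{dt}t\le C$. Finally, \eqref{eq:evolution} shows that $\|\partial_tg\|_\infty+\|\partial_t\Gamma\|_2\le Cab/t$, and \eqref{eq:integrable} follows by Cauchy--Schwarz.
\end{bfproof}

\begin{proposition}\label{prop:existence}
Theorem \ref{thm:main}(i) holds. Moreover, if $g_0$ is the metric of $\Phi_0$, there is $C_0$ such that for small $t>0$
\begin{equation}\label{eq:rates}
\sup_\Sigma|f(t)\circ\psi-\Phi_0|\le C_0t^{1/4},\qquad
\int_\Sigma|f(t)\circ\psi-\Phi_0|^2\,d\sigma_{g_0}\le C_0t,
\end{equation}
and
\begin{equation}\label{eq:small}
\lim_{t\to0}t^{(k+1)/4}\|\nabla^kA_f(t)\|_\infty=0\qquad\text{for all }k\ge0 .
\end{equation}
\end{proposition}

\begin{bfproof}
\textit{Step 1: approximate flows.}
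Let $\Phi_j\to\Phi_0$ be the smooth immersions of Lemma \ref{lem:weak}(iii). The densities of $|A_j|^2\sigma_{g_j}$ converge in $L^1$, so they are equi-integrable. Given $\rho$, for large $j$ we have $\Phi_j^{-1}(B_\rho(y))\subset\Phi_0^{-1}(B_{2\rho}(y))$, and the latter set has measure at most $C\rho^2$ by Lemma \ref{lem:weak}(i). Hence for each $\varepsilon\in(0,\varepsilon_1]$ there is $\rho(\varepsilon)>0$ for which the hypothesis of Theorem \ref{thm:KS}(i) holds for all large $j$. After decreasing $\rho(\varepsilon)$, it holds for all $j$.

The normal flows $f_j$ starting at $\Phi_j$ therefore exist on a common interval $[0,T_0]$, with
\begin{equation}\label{eq:uniform}
\|\nabla^kA_{f_j}(t)\|_\infty\le C_k\,\omega(t)\,t^{-(k+1)/4}.
\end{equation}
Here $\omega$ is bounded, independent of $j$, and tends to $0$ with $t$. By Proposition \ref{prop:integrable}, all $f_j(t)$ satisfy \eqref{eq:Lambda} with one constant. In fixed charts their Christoffel symbols are bounded in $L^2$, by the same proposition, and so are their second fundamental forms, by \eqref{eq:GB}. Every weak immersion $F$ satisfies
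\begin{equation}\label{eq:Gauss}
\partial^2_{\mu\nu}F=A_{\mu\nu}+\Gamma_{\mu\nu}^\xi\,\partial_\xi F .
\end{equation}
Together with $|\partial_tf_j|\le Ct^{-3/4}$, this bounds $f_j(t)$ in $W^{2,2}$, uniformly in $j$ and $t$.
\smallskip

\textit{Step 2: the limit.}
By Theorem \ref{thm:compact}(ii) there are diffeomorphisms $\psi_j$ such that a subsequence of $f_j(T_0)\circ\psi_j^{-1}$ converges smoothly to an immersion. Integrate \eqref{eq:evolution} and its derivatives from $T_0$, using \eqref{eq:uniform}, as in the proof of \cite[Theorem 1.2]{KS02}. This bounds all derivatives of $f_j\circ\psi_j^{-1}$ on compact subsets of $(0,T_0]\times\Sigma$. A subsequence converges to a smooth normal Willmore flow $f$ which satisfies \eqref{eq:small} and, by Fatou's lemma, \eqref{eq:integrable}. We extend $f$ to its maximal interval.

The map $\psi_j$ is an isometry between two metrics that are uniformly equivalent to $g_\Sigma$. So a subsequence converges uniformly to a bi-Lipschitz homeomorphism $\psi$. For $0<t\le T_0$ we get $f_j(t)\to\Phi(t):=f(t)\circ\psi$ uniformly, weakly in $W^{2,2}$ and strongly in $W^{1,2}$. Thus $\Phi(t)\in\E(\Sigma,\R^n)$ with uniform bounds, and $\psi\in W^{2,2}$ because $f(T_0)$ is a smooth immersion. Furthermore
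\begin{equation}\label{eq:W-upper}
\W(\Phi(t))=\lim_j\W(f_j(t))\le\lim_j\W(\Phi_j)=\W(\Phi_0).
\end{equation}
The bounds $|\partial_tf_j|\le Ct^{-3/4}$ and $\int_0^{T_0}\|\partial_tf_j\|_2^2\,dt\le C$ give \eqref{eq:rates} in the limit.
\smallskip

\textit{Step 3: the initial time.}
As $t\to0$, $\Phi(t)$ tends to $\Phi_0$ weakly in $W^{2,2}$, and $d\Phi(t)\to d\Phi_0$ boundedly and in measure. Hence $A(t)\rightharpoonup A_0$ in $L^2$. By \eqref{eq:integrable}, pulled back by $\psi$, the metric of $\Phi(t)$ converges in $L^\infty$, necessarily to $g_0$, and its Christoffel symbols converge in $L^2$. Now \eqref{eq:W-upper} and \eqref{eq:GB} give
\[
\limsup_{t\to0}\int_\Sigma|A(t)|_{g_0}^2\,d\sigma_{g_0}\le\int_\Sigma|A_0|_{g_0}^2\,d\sigma_{g_0},
\]
so $A(t)\to A_0$ strongly. By \eqref{eq:Gauss}, $\Phi(t)\to\Phi_0$ strongly in $W^{2,2}$. In particular $\W(\Phi(t))\to\W(\Phi_0)$, and \eqref{eq:energy} follows from the energy identity of $f$. Continuity for $t>0$ follows from the chain rule. The conditions of Definition \ref{def:weak} now hold with $q=2$, and \eqref{eq:energy} implies \eqref{eq:jump}.
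\end{bfproof}

\section{Estimates for a Single Surface}\label{sec:elliptic}

The main purpose of this section is the following curvature bound.

\begin{theorem}\label{thm:elliptic}
Let $\Phi_0\in\E(\Sigma,\R^n)$ and $0<\gamma<\gamma_n$. There are $\delta_0,C>0$ such that every regular $\Psi$ with $\sup_\Sigma|\Psi-\Phi_0|\le\delta_0$ and $\W(\Psi)\le\W(\Phi_0)+\gamma$ satisfies
\[
\|A\|_\infty^2\le C\big(1+\|\dW\|_2\big)\qquad\text{and}\qquad\mathcal A(\Psi)\ge\tfrac12\mathcal A(\Phi_0).
\]
\end{theorem}

We first describe how area and curvature behave under uniform convergence.

\begin{lemma}\label{lem:measures}
Let $\Psi_j$ be regular, let $\Psi_j\to\Phi_0\in\E(\Sigma,\R^n)$ uniformly, and let $\W(\Psi_j)\le\W(\Phi_0)+\gamma$ with $\gamma<4\pi$. Then the area measures satisfy $\sigma_j\rightharpoonup\sigma_0$ on $\Sigma$. Along a subsequence,
\[
|H_j|^2\sigma_j\rightharpoonup|H_0|^2\sigma_0+\nu,\qquad|A_j|^2\sigma_j\rightharpoonup|A_0|^2\sigma_0+\nu',
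\]
where $\nu,\nu'$ are nonnegative measures with $\nu(\Sigma)\le\gamma$ and $\nu'(\Sigma)\le4\gamma$.
\end{lemma}

\begin{bfproof}
By \eqref{eq:area} and \eqref{eq:GB} all these measures are bounded, so we may assume that they converge. Let $\mu=\lim\sigma_j$. Since $\Phi_0$ is Lipschitz, \eqref{eq:area} shows that a disc of radius $\rho$ in $\Sigma$ has $\mu$-measure at most $C\rho^2$. Thus $\mu=\theta\sigma_0$ with $\theta\in L^\infty$. We may also assume that $H_j\sigma_j$ converges. By Cauchy--Schwarz the limit is $h\mu$ for some $h\in L^2(\mu)$, and $|h|^2\mu\le\lim|H_j|^2\sigma_j$.

Let $D$ be a coordinate disc such that $\Phi_0$ is bi-Lipschitz on $\overline D$ (Lemma \ref{lem:weak}(i)), and let $\Omega=\R^n\setminus\Phi_0(\partial D)$. Each compact subset of $\Omega$ misses $\Psi_j(\partial D)$ for large $j$. By Theorem \ref{thm:varifold}, the varifolds of $\Psi_j|_D$ subconverge in $\Omega$ to an integral varifold. Its weight is the image of $\theta\sigma_0|_D$ under $\Phi_0$. So $\theta$ takes integer values, and the first variation formula passes to the limit:
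\begin{equation}\label{eq:first-var}
\int_D\theta\,\langle dY,d\Phi_0\rangle_{g_0}\,d\sigma_0=-2\int_D\theta\,\langle h,Y\rangle\,d\sigma_0
\end{equation}
for $Y=X\circ\Phi_0$ with $X\in C^1_c(\Omega,\R^n)$.

Any Lipschitz $Y$ with compact support in $D$ equals $X\circ\Phi_0$ for a Lipschitz $X$ with compact support in $\Omega$. Mollifying $X$ approximates $Y$ weakly$^*$ in $W^{1,\infty}$. So \eqref{eq:first-var} holds for such $Y$, and by density for all $Y\in W^{1,2}_0(D,\R^n)$. Take $Y=(\det g_0)^{-1/2}\xi^i\partial_i\Phi_0$ with $\xi\in C_c^\infty(D,\R^2)$. The left-hand side becomes $\int_D\theta\,\partial_i\xi^i\,dx$, so $\theta\in W^{1,2}(D)$. Being integer-valued, $\theta$ is constant on $D$, and hence on $\Sigma$.

The diameter bound in \eqref{eq:area} excludes $\theta=0$. Then \eqref{eq:first-var} gives $h=H_0$, and
\[
\theta\,\W(\Phi_0)\le\W(\Phi_0)+\gamma<2\W(\Phi_0)
\]
because $\W(\Phi_0)\ge4\pi$. Thus $\theta=1$, whichever subsequence was chosen. This proves $\sigma_j\rightharpoonup\sigma_0$ and the claims about $\nu$.

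The limit varifold in $\Omega$ is now that of $\Phi_0|_D$. Its generalized second fundamental form is $A_0$, by the approximation in Lemma \ref{lem:weak}(iii). Theorem \ref{thm:varifold} gives $\nu'\ge0$ on each $D$, and \eqref{eq:GB} gives $\nu'(\Sigma)=4\nu(\Sigma)$.
\end{bfproof}

\begin{bfproof}[Proof of Theorem \ref{thm:elliptic}]
The area bound follows from Lemma \ref{lem:measures} by contradiction. If the curvature bound fails, there are $\Psi_j$ as in that lemma such that $m_j=\|A_j\|_\infty$ satisfies $m_j^2\ge j(1+\|\dW_j\|_2)$. Choose $x_j$ with $|A_j|(x_j)=m_j$. We may assume that $x_j\to x_0$ and that the measures in the lemma converge. The immersions $F_j=m_j(\Psi_j-\Psi_j(x_j))$ satisfy $|A|\le1$ and $\|\dW\|_2\le1/j$.
\smallskip

\textit{Step 1: the blow-up.}
Near each point, $F_j$ is the graph of a function $w$ on a disc of fixed radius, with $\|w\|_{C^2}\le C$. Splitting $H=(H',H'')\in\R^2\times\R^{n-2}$, we have
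\[
\Delta_gH=\dW-\divop_g(S\,dF_j),\qquad g^{\mu\nu}\partial^2_{\mu\nu}w=2(H''-Dw\,H').
\]
The coefficients are uniformly Lipschitz, and $H$ and $S$ are bounded. On smaller discs the first equation bounds $H$ in $W^{1,4}$, and the second then bounds $w$ in $W^{3,4}\subset C^{2,1/2}$. By Theorem \ref{thm:compact} and \eqref{eq:area} we obtain a proper limit $F:M\to\R^n$, and the local graphs converge in $C^2$. In particular $|A_F|(o)=1$. The limit solves the two equations with $\dW=0$. Using them alternately shows that $F$ is smooth.

For $K$ and $\iota_j$ as in Theorem \ref{thm:compact} we have $\diam\Phi_0(\iota_j(K))\to0$. By Lemma \ref{lem:weak}(i), the sets $\iota_j(K)$ shrink to $x_0$. So every such $K$ embeds in a disc, and $M$ is noncompact and of genus zero. Lemma \ref{lem:measures} gives
\[
\W(F)\le\nu(\{x_0\})\le\gamma,\qquad\int_M|A_F|^2\,d\sigma_g\le\nu'(\{x_0\})\le4\gamma .
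\]
For $n\ge4$ this contradicts Theorem \ref{thm:rigidity}(i).
\smallskip

\textit{Step 2: the case $n=3$.}
Fix a small disc $D\ni x_0$ such that $\Phi_0$ is bi-Lipschitz on $\overline D$. For small $\rho$ let $K_\rho=\{z\in D:|\Phi_0(z)-\Phi_0(x_0)|\le\rho\}$, and put $\hat\nu=|H_0|^2\sigma_0+\nu$. We use Lemma \ref{lem:measures}, and we estimate the term containing $\langle F-y,H\rangle$ by Cauchy--Schwarz, noting that the weight $|\Phi_0-\Phi_0(x_0)|^2$ vanishes at $x_0$. This gives
\[
\limsup_{j\to\infty}\Theta_{\Psi_j|_D}(\Psi_j(x_j),\rho)
\le\frac{\sigma_0(K_\rho)}{\rho^2}
+\Big(\frac{\sigma_0(K_\rho)}{\rho^2}\,\hat\nu(K_\rho\setminus\{x_0\})\Big)^{1/2}
+\frac{\hat\nu(K_\rho)}4 .
\]
By Lemma \ref{lem:weak}(ii), the upper limit of the right-hand side as $\rho\to0$ is at most $\pi+\gamma/4$. The quantity $\Theta$ is scale-invariant and monotone, and its integrand is nonnegative. Therefore
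\[
\Theta_F(0,R)\le\liminf_{j\to\infty}\Theta_{\Psi_j|_D}(\Psi_j(x_j),R/m_j)\le\pi+\gamma/4<2\pi\qquad\text{for all }R>0 .
\]
Since $F$ has bounded area ratios and $H_F\in L^2$, we have $\Theta_F(y,R)\to\pi\theta_\infty+\W(F)/4$ as $R\to\infty$, for every centre $y$. Hence $\theta_\infty<2$, and $F$ is injective by Theorem \ref{thm:Simon}(i). By Theorem \ref{thm:rigidity}(ii), $F(M)$ is a plane. This contradicts $|A_F|(o)=1$.
\end{bfproof}

We shall also have to pass from $L^2$ to $L^\infty$ bounds without reference to a parametrization. The argument is a variant of those behind the diameter bounds in \cite{Sim,Top08}.

\begin{lemma}\label{lem:sup}
Let $\Psi$ be regular with $\W(\Psi)\le W$, and let $w\ge0$ be a Lipschitz function on $\Sigma$ with $|dw|_g\le1$. Then
\[
\|w\|_\infty^2\,\min\big\{\|w\|_\infty^2,\mathcal A(\Psi)\big\}\le C(n,W)\,\|w\|_2^2 .
\]
\end{lemma}

\begin{bfproof}
Let $L=\max w$. The claim is clear if $w\ge L/2$ everywhere. Otherwise $w$ takes all values in $[L/2,L]$. Divide this interval into $N$ equal parts of length $2\ell$. For one of them, with midpoint $s$, we have $\int_{\{|w-s|<\ell\}}|H|^2d\sigma_g\le W/N$. If $N=N(n,W)$ is large, \eqref{eq:MS} gives $\|\zeta\|_2\le C\|d\zeta\|_1$ for all $\zeta$ supported in that set.

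Apply this to piecewise linear cut-off functions of $|w-s|$. The positive nondecreasing function $\alpha(r)=\sigma_g(\{|w-s|<r\})$ then satisfies $\sqrt\alpha\le C\alpha'$ a.e.\ on $(0,\ell)$. Hence $\alpha(\ell)\ge\ell^2/C$, and $\|w\|_2^2\ge L^2\alpha(\ell)/4\ge L^4/C$.
\end{bfproof}

\section{The Distance from a Smooth Flow}\label{sec:distance}

In this section $f$ is a normal Willmore flow, smooth on $[0,T_1]\times\Sigma$, and $\kappa$ is a positive continuous function such that
\begin{equation}\label{eq:kappa}
\|\nabla^kA_f(t)\|_\infty\le\kappa(t)^{k+1}\qquad(k=0,1,2,3).
\end{equation}
Since $f(t)$ may have self-intersections, we must specify the sheet from which the distance is measured. Let $\mathcal N$ be the set of triples $(t,z,v)$ with $v$ normal to $f(t)$ at $z\in\Sigma$ and $\kappa(t)|v|<\frac12$. The map $(t,z,v)\mapsto(t,f(t,z)+v)$ is a local diffeomorphism from $\mathcal N$ to $[0,T_1]\times\R^n$. We write its local inverses as $(t,y)\mapsto(t,\Pi(t,y),v(t,y))$ and set $\eta=\frac12|v|^2$. Differentiating $y=f(t,\Pi)+v$ and taking the scalar product with $v$ gives
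\begin{equation}\label{eq:eta}
D_y\eta=v,\qquad\partial_t\eta=\langle v,\dW_f(t,\Pi)\rangle .
\end{equation}

A \emph{lift} of a continuous map $\Psi(t,x)$ is a continuous pair $(p,u)$ such that
\[
(t,p(t,x),u(t,x))\in\mathcal N,\qquad\Psi(t,x)=f(t,p(t,x))+u(t,x).
\]
The map $p(t,\cdot)$ need not be injective. At points of the compact set $\{\kappa|v|\le\frac14\}$, local inverses exist on balls of a uniform radius and are uniformly Lipschitz. Consequently a lift extends uniquely along any homotopy of $\Psi$, and in particular forward in time, for as long as $\kappa|u|$ stays below $\frac14$. Its modulus of continuity is controlled by that of $\Psi$.

\begin{proposition}\label{prop:distance}
Let $\Psi$ be a weak Willmore flow with a lift $(p,u)$ on a time interval $(0,T')$. Then $E(t)=\int_\Sigma|u|^2\,d\sigma_g$ agrees a.e.\ with a locally absolutely continuous function, and
\begin{equation}\label{eq:Gronwall}
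E'\le C_*\big(\kappa^4+\|A\|_\infty^4+\|\dW\|_2^2\big)E\qquad\text{a.e.\ in }(0,T').
\end{equation}
Here $g$, $A$ and $\dW$ belong to $\Psi(t)$, and $C_*$ depends only on $n$.
\end{proposition}

\begin{bfproof}
A bar denotes a quantity of $f(t)$ evaluated at $p(t,x)$. Locally $\frac12|u|^2=\eta(t,\Psi)$. We apply Lemma \ref{lem:transport} to this function multiplied by a cut-off function of time. By \eqref{eq:eta} and the chain rule the tangential velocity drops out, and
\begin{equation}\label{eq:E-prime}
\frac12E'=-\int_\Sigma\langle u,\dW-\overline{\dW}\rangle\,d\sigma_g+\int_\Sigma|u|^2\langle H,\dW\rangle\,d\sigma_g
\end{equation}
in the sense of distributions. The right-hand side is locally integrable in time, which proves the first claim. Now fix a time at which $\Psi$ is regular, work in a $W^{4,2}$ parametrization, and set
\[
m=\kappa+\|A\|_\infty,\qquad e=|du|+m|u| .
\]
All constants below depend only on $n$. Derivatives of $\R^n$-valued functions are taken componentwise.
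\smallskip

\textit{Step 1: comparison of the curvatures.}
Let $P$ be the orthogonal projection onto the tangent plane of $\Psi$, and $Q=1-P$. We regard tensors on either surface as tensors on $\R^n$ by composing with the tangential projection. For instance, $S=2\langle A,H\rangle-|H|^2P$ is an $n\times n$ matrix. For a smooth function $G$ on an open subset of $\R^n$,
\begin{equation}\label{eq:chain}
d(G\circ\Psi)=DG\,P,\qquad\nabla^2(G\circ\Psi)=D^2G(P\,\cdot\,,P\,\cdot\,)+DG\,A,
\end{equation}
and the same formulas hold for $f$.

The quantities $\bar H$ and $\bar S$ are the values along $\Psi$ of the local ambient functions $H_f\circ\Pi$ and $S_f\circ\Pi$, which we denote by the same symbols. After scaling to $\kappa=1$, \eqref{eq:kappa} bounds the local graphs of $f$ in $C^5$. Scaling back,
\[
|D^kv|\le C\kappa^{k-1}\ \ (1\le k\le3),\qquad
|D^k\bar H|\le C\kappa^{k+1},\quad|D^k\bar S|\le C\kappa^{k+2}\ \ (0\le k\le3).
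\]
The local inverse continues along the normal segment from $f(p(x))$ to $\Psi(x)$, which has length $|u(x)|$. We use these bounds to compare values at its two ends.

At $f(p)$ we have $Dv=\bar Q$. So $Dv(\Psi)=\bar Q+O(\kappa|u|)$ and $du=\bar QP+O(\kappa|u|)$. Projections of equal rank satisfy $|P-\bar P|^2=2|\bar QP|^2$, whence
\[
|P-\bar P|\le Ce,\qquad|Dv(\Psi)-Q|\le Ce .
\]
Apply \eqref{eq:chain} with $G=v$ on both surfaces. Since $v$ vanishes on $f$,
\[
\nabla^2u=D^2v(\Psi)(P\,\cdot\,,P\,\cdot\,)+Dv(\Psi)A,\qquad
0=D^2v(f(p))(\bar P\,\cdot\,,\bar P\,\cdot\,)+\bar A .
\]
Subtracting, using $QA=A$, and then taking the trace, we find
\begin{equation}\label{eq:A-diff}
A-\bar A=\nabla^2u+O(me),\qquad H-\bar H=\tfrac12\Delta_gu+O(me).
\end{equation}
It follows that
\begin{equation}\label{eq:S-diff}
|S-\bar S|\le Cm\big(|\nabla^2u|+me\big).
\end{equation}

\textit{Step 2: comparison of the Willmore operators.}
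Let $\bar S_b$ be the $b$-th column of $\bar S$. By \eqref{eq:chain} and $\Delta_g\Psi=2H$,
\[
\Delta_g\bar H+\divop_g(\bar S\,d\Psi)
=\sum_{a,b=1}^nP_{ab}\big(D_aD_b\bar H+D_a\bar S_b\big)+2\big(D\bar H+\bar S\big)H,
\]
where the ambient functions are evaluated at $\Psi$. If we evaluate them at $f(p)$ instead and replace $P,H$ by $\bar P,\bar H$, the right-hand side becomes $\overline{\dW}$, by \eqref{eq:operator}. The error made is at most
\[
C\big(\kappa^4|u|+\kappa^3|P-\bar P|+\kappa^2|H-\bar H|\big).
\]
With Step 1 this gives
\[
\dW-\overline{\dW}=\Delta_g(H-\bar H)+\divop_g\big((S-\bar S)\,d\Psi\big)+O\big(m^2|\nabla^2u|+m^3e\big).
\]
We multiply by $u$, integrate by parts, and use \eqref{eq:A-diff}, \eqref{eq:S-diff} and $m|u|\le e$:
\[
\int_\Sigma\langle u,\dW-\overline{\dW}\rangle\,d\sigma_g
\ge\frac12\|\Delta_gu\|_2^2-C\int_\Sigma\big(me|\nabla^2u|+m^2e^2\big)\,d\sigma_g .
\]
The Gauss curvature of $\Psi$ is bounded by $m^2$, so Bochner's formula gives $\|\nabla^2u\|_2^2\le\|\Delta_gu\|_2^2+m^2\|e\|_2^2$. By Young's inequality,
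\begin{equation}\label{eq:coercive}
\int_\Sigma\langle u,\dW-\overline{\dW}\rangle\,d\sigma_g\ge\frac14\|\Delta_gu\|_2^2-Cm^2\|e\|_2^2 .
\end{equation}

\textit{Step 3: conclusion.}
Inequality \eqref{eq:MS} with $\zeta=|u|^2$ gives $\|u\|_4^2\le C\|u\|_2\|e\|_2$. The last term of \eqref{eq:E-prime} is therefore at most
\[
m\|u\|_4^2\,\|\dW\|_2\le m^2\|e\|_2^2+C\|\dW\|_2^2\,E .
\]
Together with \eqref{eq:coercive}, this yields
\[
\frac12E'+\frac14\|\Delta_gu\|_2^2\le Cm^2\|e\|_2^2+C\|\dW\|_2^2\,E .
\]
Finally $\|du\|_2^2\le\|u\|_2\|\Delta_gu\|_2$, so $Cm^2\|e\|_2^2\le\frac14\|\Delta_gu\|_2^2+C'm^4E$. This proves \eqref{eq:Gronwall}.
\end{bfproof}

\section{Uniqueness of Weak Flows}\label{sec:uniqueness}

We first prove uniqueness for a short time.

\begin{proposition}\label{prop:local}
Let $\Psi$ be an admissible weak Willmore flow with initial datum $\Phi_0$. Let $f$ be a smooth normal Willmore flow on $(0,T_0]$ and $\psi$ a homeomorphism of $\Sigma$ for which \eqref{eq:rates} and \eqref{eq:small} hold. Then there are $T_1>0$ and a continuous family of homeomorphisms $p_t$, $0\le t\le T_1$, with
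\[
p_0=\psi,\qquad\Psi(t)=f(t)\circ p_t\quad(0<t\le T_1).
\]
If $\Psi$ is normal, then $p_t=\psi$ for all $t$.
\end{proposition}

\begin{bfproof}
\textit{Step 1: bounds for $\Psi$.}
By \eqref{eq:jump} and the continuity of $\Psi$, there are $\gamma\in(0,\gamma_n)$ and $T_*\in(0,1]$ such that Theorem \ref{thm:elliptic} applies to $\Psi(t)$ for a.e.\ $t<T_*$. With Definition \ref{def:weak}(iii), and $T_*$ smaller than the existence time of $\Psi$, this gives
\[
K:=C_0\exp\Big(C_*\int_0^{T_*}\big(\|A\|_\infty^4+\|\dW\|_2^2\big)\,dt\Big)<\infty .
\]
At these times the energy is bounded above and the area is bounded below. By Lemma \ref{lem:sup} there is $K'$ such that, for a.e.\ $t<T_*$ and every Lipschitz $w\ge0$ with $|dw|_g\le1$,
\begin{equation}\label{eq:K-prime}
\|w\|_2^2\le Ks\ \text{ and }\ 0<s\le2\quad\Longrightarrow\quad\|w\|_\infty\le K's^{1/4}.
\end{equation}
Choose $\varepsilon>0$ with
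\[
C_*\varepsilon^4\le\tfrac12,\qquad K'\varepsilon\le\tfrac18,\qquad C_0\varepsilon\le\tfrac18 .
\]
Then choose $T_1\le\min\{T_*,T_0/2\}$ so small that on $(0,2T_1]$ the bounds \eqref{eq:rates} hold and $\|\nabla^kA_f(t)\|_\infty\le(\varepsilon t^{-1/4})^{k+1}$ for $k\le3$. This is possible by \eqref{eq:small}. For $0<\tau\le T_1$, the flow $f(\,\cdot+\tau)$ satisfies \eqref{eq:kappa} on $[0,T_1]$ with
\[
\kappa(t)=\varepsilon(t+\tau)^{-1/4}.
\]

\textit{Step 2: comparison with $f(\,\cdot+\tau)$.}
Starting from $(\psi,0)$, lift the straight homotopy from $f(\tau)\circ\psi$ to $\Phi_0$. By \eqref{eq:eta}, $|v|$ grows no faster than the distance travelled. By \eqref{eq:rates} we thus have $\kappa(0)|v|\le C_0\varepsilon\le\frac18$ throughout. We obtain a lift $(p^\tau,u^\tau)$ of $\Phi_0$ at time $0$ with $|u^\tau|\le|f(\tau)\circ\psi-\Phi_0|$ pointwise. In particular
\[
E(0)=\int_\Sigma|u^\tau(0)|^2\,d\sigma_{g_0}\le C_0\tau .
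\]

Extend it to a lift of $\Psi$ for as long as $\kappa|u^\tau|<\frac14$. By Lemma \ref{lem:measures} and the continuity of $u^\tau$, we have $E(s)\to E(0)$ as $s\to0$ outside a null set of times. Proposition \ref{prop:distance} and Gronwall's lemma give, for a.e.\ $t$,
\[
E(t)\le K\tau\Big(\frac{t+\tau}\tau\Big)^{C_*\varepsilon^4}\le K\tau^{1/2}(t+\tau)^{1/2}.
\]
By \eqref{eq:eta}, the function $w=|u^\tau|$ satisfies $|dw|_g\le1$. So \eqref{eq:K-prime} gives
\begin{equation}\label{eq:u-small}
\sup_\Sigma|u^\tau(t)|\le K'\tau^{1/8}(t+\tau)^{1/8}
\end{equation}
for a.e.\ $t$, and by continuity for every $t$ in the interval of the lift. Hence $\kappa|u^\tau|\le K'\varepsilon\le\frac18$ there. It follows that the lift exists, and satisfies \eqref{eq:u-small}, on all of $[0,T_1]$.
\smallskip

\textit{Step 3: the limit $\tau\to0$.}
Let $t_1>0$. For $t\ge t_1$ the points $(t+\tau,p^\tau,u^\tau)$ stay in a fixed compact set on which $(s,z,v)\mapsto(s,f(s,z)+v)$ is a local diffeomorphism. So the maps $p^\tau$ are equicontinuous on $[t_1,T_1]\times\Sigma$. A sequence of them converges locally uniformly on $(0,T_1]\times\Sigma$ to a continuous map $p$. By \eqref{eq:u-small}, $\Psi(t)=f(t)\circ p_t$.

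To see that $p_t\to\psi$, fix $x$ and follow the point $z=\psi^{-1}(p^\tau)$, first along the initial homotopy and then up to time $t$. This is a path starting at $x$. By \eqref{eq:rates} and \eqref{eq:u-small}, all its points satisfy
\[
|\Phi_0(z)-\Phi_0(x)|\le C(t+\tau)^{1/4}+\sup_{[0,t]\times\Sigma}|\Psi-\Phi_0| .
\]
For small $t$ and $\tau$, Lemma \ref{lem:weak}(i) bounds the diameter of the path by a constant multiple of the right-hand side. Letting $\tau\to0$ and then $t\to0$, we get $\psi^{-1}\circ p_t\to\id$ uniformly. In particular $p_t$ is homotopic to $\psi$, so it is a homeomorphism by Lemma \ref{lem:weak}(iv).

Finally, for $t>0$ the map $p$ is locally a smooth function of $(t,\Psi)$, so the chain rule gives $\partial_t\Psi=(\partial_tf)(t,p)+df(\partial_tp)$. The first term is normal to $\Psi$ and the second is tangential. If $\Psi$ is normal, then $\partial_tp=0$ and $p_t=\psi$.
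\end{bfproof}

\begin{bfproof}[Proof of Theorem \ref{thm:main}]
Part (i) is contained in Proposition \ref{prop:existence}. For (ii), consider continuous families of maps $\varphi_t:\Sigma\to\Sigma$, defined on an interval $J\subset[0,T)$ containing $0$, with $\varphi_0=\id$ and $\Psi^2(t)=\Psi^1(t)\circ\varphi_t$. By Lemma \ref{lem:weak}(iv), each $\varphi_t$ is then a bi-Lipschitz homeomorphism. Take such a family which has no proper extension, and suppose that $t_0=\sup J<T$.

We first show that $t_0\in J$, which is clear if $t_0=0$. As $t\uparrow t_0$, the continuity of both flows gives $\Psi^1(t_0)\circ\varphi_t\to\Psi^2(t_0)$ uniformly. Apply Lemma \ref{lem:weak}(i) to $\Psi^1(t_0)$ and to the paths $t\mapsto\varphi_t(x)$. It shows that $\varphi_t$ is uniformly Cauchy as $t\uparrow t_0$. So the family extends to $t_0$, and $t_0\in J$.

Let $(f,\psi)$ be given by Proposition \ref{prop:existence} for the datum $\Psi^1(t_0)$. Then $(f,\psi\circ\varphi_{t_0})$ satisfies \eqref{eq:rates} and \eqref{eq:small} for the datum $\Psi^2(t_0)$. By Proposition \ref{prop:local}, for small $s>0$,
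\[
\Psi^i(t_0+s)=f(s)\circ p^i_s,\qquad p^1_0=\psi,\quad p^2_0=\psi\circ\varphi_{t_0}.
\]
Now $\varphi_{t_0+s}=(p^1_s)^{-1}\circ p^2_s$ extends the family, which is a contradiction. Hence $J=[0,T)$.

If both flows are normal, Proposition \ref{prop:local} shows that whenever they agree at some time, they agree for a short time afterwards. By continuity they agree on $[0,T)$.
\end{bfproof}

\begin{bfproof}[Proof of Corollary \ref{cor:8pi}]
By \eqref{eq:energy} we have $\W(f(t))\le8\pi$, so Theorem \ref{thm:KS}(ii) gives global existence and convergence.

Let $\Phi_0$ be conformal. For $t>0$ let $\chi_t$ be the diffeomorphism of $S^2$ which makes $f(t)\circ\chi_t$ conformal, has the orientation of $\psi$, and agrees with $\psi$ at three fixed points. It is smooth in $(t,x)$ by \cite{AB} and elliptic regularity. The metric of $\Phi(t)$ tends in $L^\infty$ to the conformal metric $g_0$ as $t\to0$. Hence the quasiconformal maps $\psi^{-1}\circ\chi_t$ have dilatation tending to $1$. As they fix three points, they converge uniformly to the identity.

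Thus $f(t)\circ\chi_t=\Phi(t)\circ\psi^{-1}\circ\chi_t$ tends uniformly to $\Phi_0$. It is a conformal weak Willmore flow, admissible by \eqref{eq:energy}. For two admissible conformal flows, the maps $\varphi_t$ of Theorem \ref{thm:main}(ii) are bi-Lipschitz, orientation preserving and a.e.\ conformal. So they belong to $\Aut(S^2)$.
\end{bfproof}

\begin{bfproof}[Proof of Corollary \ref{cor:PR}]
Let $\Phi$ be a solution in $\mathscr W^{\varepsilon,\delta}_{[0,T)}(S^2,\R^3)$. By Theorem \ref{thm:PR}(ii), we have $\partial_t\Phi\in L^2((0,T'),L^{3/2})$ and $\Phi\in L^2((0,T'),W^{2,3})$ for $T'<T$. The slices are uniformly Lipschitz, so $\Phi$ has a representative which is continuous on $[0,T)\times S^2$. Each of its slices is a limit, weakly in $W^{2,2}$ and strongly in $W^{1,2}$, of conformal slices satisfying \eqref{eq:PR-small} and \eqref{eq:PR-balance}. Hence every slice is a conformal weak immersion with these properties. So $\Phi$ is a weak Willmore flow with $q=3/2$, and it is admissible if $\varepsilon<4\pi$.

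If $\Phi^1,\Phi^2$ are two such solutions with the same trace, it follows as in the previous proof that $\Phi^2(t)=\Phi^1(t)\circ\alpha_t$ for a continuous path $\alpha_t\in\Aut(S^2)$ with $\alpha_0=\id$. We finish with the local uniqueness of the balanced parametrization, as in \cite[Section 3]{PR22}. By a change of variables, the two integrals \eqref{eq:PR-balance} for $\Phi^1(t)\circ\alpha$ are
\[
\mathcal F_t(\alpha)=\Big(\int_{S^2}(I\circ\alpha^{-1})\,e^{2\lambda}\,d\sigma,\ \int_{S^2}(\Phi^1(t)-c)\times(I\circ\alpha^{-1})\,(\alpha^{-1})^\star d\sigma\Big).
\]
By \eqref{eq:PR-small}, near the identity $\mathcal F_t$ is within $C\delta$, in $C^1$, of the map in Theorem \ref{thm:PR}(iii). For small $\delta$ it is therefore injective on a neighbourhood of the identity which does not depend on $t$. Since $\mathcal F_t(\alpha_t)=0=\mathcal F_t(\id)$, the set $\{t:\alpha_t=\id\}$ is open and closed in $[0,T)$. Thus $\Phi^1=\Phi^2$.
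\end{bfproof}

\appendix

\section{The Local Structure of Weak Immersions}

The following facts are essentially known, see \cite{KuL,Riv16}. Part (iii) is the mollification argument of \textsc{Schoen} and \textsc{Uhlenbeck}, as used in \cite{KuL}. We include a proof because we need them in arbitrary coordinates.

\begin{lemma}\label{lem:weak}
Let $\Phi_0\in\E(\Sigma,\R^n)$, with area measure $\sigma_0$. There are $r_0,C>0$ such that:
\begin{enumerate}
\item $\dist(x,z)\le C|\Phi_0(x)-\Phi_0(z)|$ whenever $\dist(x,z)\le r_0$. Every connected set $Z\subset\Sigma$ with $\diam\Phi_0(Z)<r_0/C$ satisfies $\diam Z\le C\diam\Phi_0(Z)$.
\item For every $x$, as $\rho\to0$,
\[
\sigma_0\big(\{z:\dist(x,z)\le r_0,\ |\Phi_0(z)-\Phi_0(x)|\le\rho\}\big)\le(\pi+o(1))\rho^2 .
\]
\item There are smooth immersions $\Phi_j$, satisfying \eqref{eq:Lambda} with one constant, which converge to $\Phi_0$ uniformly and in $W^{2,2}$. Consequently $\W(\Phi_j)\to\W(\Phi_0)$, $\W(\Phi_0)\ge4\pi$, and
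\begin{equation}\label{eq:GB}
\int_\Sigma|A_0|^2\,d\sigma_0=4\W(\Phi_0)-4\pi\chi(\Sigma).
\end{equation}
\item If $\varphi:\Sigma\to\Sigma$ is continuous and homotopic to a homeomorphism, and $\Phi_0\circ\varphi\in\E(\Sigma,\R^n)$, then $\varphi$ is a bi-Lipschitz homeomorphism.
\end{enumerate}
\end{lemma}

\begin{bfproof}
We work in finitely many charts. In each of them $d\Phi_0$ takes values in a compact set of injective matrices. Let $L_{x,r}$ be its mean value on the disc $D_r(x)$. By the Lipschitz bound and Poincar\'e's inequality,
\begin{equation}\label{eq:VMO}
r^{-2}\int_{D_r(x)}|d\Phi_0-L_{x,r}|^4\le C\int_{D_r(x)}|D^2\Phi_0|^2=o(1)\qquad(r\to0),
\end{equation}
uniformly in $x$. So $|L_{x,r}\xi|\ge|\xi|/C$ for small $r$, and Morrey's inequality gives
\[
\Phi_0(z)-\Phi_0(x)=L_{x,r}(z-x)+o(r)\qquad\text{for }|z-x|\le r .
\]
Taking $r=|z-x|$ proves the first claim of (i). The second follows because $Z$ contains no two points at distance exactly $r_0$.

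By (i), the set in (ii) lies in $D_r(x)$ for some $r=C\rho$. It therefore lies in the ellipse $\{|L_{x,r}(z-x)|\le(1+o(1))\rho\}$. By \eqref{eq:VMO}, the Jacobians of $\Phi_0$ and $L_{x,r}$ differ by $o(r^2)$ in $L^1(D_r(x))$. This proves (ii).

For (iii), mollify $\Phi_0$ at scale $r$ in each chart and glue with a fixed partition of unity. The resulting maps converge to $\Phi_0$ uniformly and in $W^{2,2}$. Up to an error $O(r)$, their differential at $x$ is a weighted mean of $d\Phi_0$ over $D_{Cr}(x)$ with weight $O(r^{-2})$. By \eqref{eq:VMO} it equals $L_{x,Cr}+o(1)$, which gives \eqref{eq:Lambda} with a uniform constant. The curvatures then converge in $L^2$. The remaining claims follow from Theorem \ref{thm:Simon}(ii) and the Gauss--Bonnet theorem for $\Phi_j$.

For (iv), apply (i) to $\Phi_0$ and to $\Phi_0\circ\varphi$. It shows that $\varphi$ is locally bi-Lipschitz. By invariance of domain and compactness, $\varphi$ is a covering map. It is surjective on the fundamental group, so it has one sheet.
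\end{bfproof}

\section{The Area Element along a Weak Flow}

\begin{lemma}\label{lem:transport}
Let $\Psi$ be a weak Willmore flow, and write $\partial_t\Psi=-\dW+d\Psi(U)$. Let $\zeta$ be continuous with compact support in $(0,T)\times\Sigma$, with spatial differential $d\zeta\in L^\infty$ and with $\partial_t\zeta\in L^1$. Then
\[
\int_0^T\!\int_\Sigma\big(\partial_t\zeta-d\zeta(U)+2\zeta\langle H,\dW\rangle\big)\,d\sigma_g\,dt=0 .
\]
\end{lemma}

\begin{bfproof}
We work in a chart and on a compact time interval in $(0,T)$, where $d\Psi$ takes values in a compact set of injective matrices. Let $J$ be a smooth, compactly supported function of $\xi=(\xi_1,\xi_2)\in\R^{n\times2}$ which equals $\sqrt{\det(\xi^T\xi)}$ near that set. Write $J^i=\partial J/\partial\xi_i$. The space-time mollifications $\Psi_s$ of $\Psi$ satisfy
\[
\partial_t\big(J(d\Psi_s)\big)=\partial_i\big\langle J^i(d\Psi_s),\partial_t\Psi_s\big\rangle-\big\langle\partial_i(J^i(d\Psi_s)),\partial_t\Psi_s\big\rangle .
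\]
As $s\to0$, we have $\partial_t\Psi_s\to\partial_t\Psi$ locally in $L^2_tL^q_x$. Since $q'<\infty$, dominated convergence gives $\partial_i(J^i(d\Psi_s))\to\partial_i(J^i(d\Psi))$ locally in $L^2_tL^{q'}_x$. So the identity holds for $\Psi$ in the sense of distributions.

Now $J^i(d\Psi)=\sqrt{\det g}\,g^{ij}\partial_j\Psi$, and its divergence is $2\sqrt{\det g}\,H$. Hence
\[
\partial_t\sqrt{\det g}=\partial_i\big(\sqrt{\det g}\,U^i\big)+2\sqrt{\det g}\,\langle H,\dW\rangle .
\]
This is the claim for smooth $\zeta$. The general case follows by mollifying $\zeta$, because $\det g$ is bounded and both $U$ and $\langle H,\dW\rangle$ are locally integrable.
\end{bfproof}

\end{document}
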